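\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\GG{\mathbb{G}}
\def\Ad{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\CH{\mathrm{CH}}
\def\Cusp{\mathrm{Cusp}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\title{The Tate conjecture for Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Tate conjecture in every codimension for the smooth toroidal compactifications of the moduli spaces of Drinfeld $\FF_q[T]$-modules of arbitrary rank and level, over $\FF_q(T)$ and its finitely generated extensions. The Tate classes are spanned by the boundary strata. We also prove the conjecture for the product of any two of these varieties. Homological and numerical equivalence therefore agree on them, and the projective ones satisfy the Lefschetz and K\"unneth standard conjectures. The proof combines excision along the boundary stratification with a computation of the lowest weight cohomology of the open moduli space in each degree.
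\\~\\
\noindent 2020 Mathematics Subject Classification: 14C25, 11G09, 11F75
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Drinfeld modular varieties and their compactifications}
Let $q$ be a power of a prime $p$, let $A=\FF_q[T]$ and let $F=\FF_q(T)$. For $r\geq1$ and a nonconstant $N\in A$, let $M^r_N$ be the moduli space over $F$ of Drinfeld $A$-modules of rank $r$ with a full level $N$ structure \cite{Dr}. It is a smooth affine variety of dimension $r-1$, and it plays the role of a Shimura variety for $\GL_r$ over $F$.

Fukaya, Kato and Sharifi \cite{FKS} constructed toroidal compactifications of $M^r_N$, indexed by cone decompositions. We call such a compactification $X$ a \emph{smooth toroidal compactification of rank $r$} if it is smooth over $F$ and its boundary is a divisor with normal crossings. Every cone decomposition has a refinement with this property. The \emph{strata} of $X$ are the connected components of the loci in $X_{\overline F}$ where exactly $m$ branches of the boundary meet, for $m\geq0$.

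\subsection*{The Tate conjecture}
Let $Y$ be smooth and proper over $F$ and let $\ell\neq p$. An element of $H^{2i}(Y_{\overline F},\QQ_\ell(i))$ is a \emph{Tate class} if it is fixed by an open subgroup of $\Gal_F$. The Tate conjecture \cite{Ta} predicts that these classes are spanned by algebraic cycles.

\subsubsection*{Boundary strata and products}
Our first result proves the conjecture for Drinfeld modular varieties, with explicit cycles.

\begin{theorem}\label{thm:strata}
Let $X$ be a smooth toroidal compactification of $M^r_N$. For every $\ell\neq p$, the Tate classes of $X$ are spanned by the classes of the closures of its strata.
\end{theorem}

On a product there are further Tate classes, which come from cusp forms. These are algebraic as well.

\begin{theorem}\label{thm:products}
Let $X,X'$ be smooth toroidal compactifications of any ranks and levels, and let $Y=X$ or $Y=X\times X'$. Let $\ell\neq p$ and $i\geq0$.
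\begin{enumerate}[label=(\alph*)]
\item For every finitely generated extension $L$ of $F$, the cycle class map
\[\CH^i(Y_L)\otimes\QQ_\ell\to H^{2i}(Y_{\overline L},\QQ_\ell(i))^{\Gal_L}\]
is surjective.
\item Numerical and $\ell$-adic homological equivalence agree on $Y_{\overline F}$.
\item If $L/F$ is finite, the rank of $\CH^i(Y_L)$ modulo numerical equivalence equals the order of the pole at $s=i+1$ of the $L$-function of $H^{2i}(Y)$ over $L$.
\end{enumerate}
\end{theorem}

By \cite{Kl} and the hard Lefschetz theorem \cite{De}, part (b) for $X\times X$ has the following consequence.

\begin{corollary}
Every projective smooth toroidal compactification of $M^r_N$ satisfies the standard conjectures of Lefschetz and K\"unneth type.
\end{corollary}

\subsubsection*{The interior}
Here is the plan of the proof. Call $W_jH^j$ the \emph{pure cohomology} of a smooth variety. By excision, the cohomology of $X$ is built from the pure cohomology of its strata. We show that each stratum is universally homeomorphic to an open subset of $M^h_N\times\GG_m^n$ for some $h\leq r$. This reduces the problem to the open varieties, for which we prove the following.

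\begin{theorem}\label{thm:pure}
Let $r\geq2$ and let $\ell$ be a prime not dividing $r!\,|\GL_r(\FF_q)|$. With coefficients in $\overline\QQ_\ell$, we have $W_jH^j(M^r_N)=0$ for $j\neq 0,r-1$, and
\[W_{r-1}H^{r-1}(M^r_N)=\bigoplus_\pi\,(\pi^\infty)^{K(N)}\otimes R(\pi)\,.\]
The sum is over the cuspidal automorphic representations of $\GL_r$ over $F$ whose component at $\infty$ is the Steinberg representation. Each $R(\pi)$ has dimension $r$ and is irreducible under every open subgroup of $\Gal_F$.
\end{theorem}

The main point is that Eisenstein series contribute no pure classes. The restriction on $\ell$ is harmless, since Theorems \ref{thm:strata} and \ref{thm:products} can be transferred from one prime to all others.

\subsection*{Relation to other work}

\subsubsection*{Cohomology of Drinfeld modular varieties}
For $r=2$ the variety $X$ is a curve. Its cohomology was determined by Drinfeld \cite{Dr}, and the Tate conjecture for a product of two curves over $F$ is due to Zarhin and Mori, see \cite{Ta}. For $N=T$ the open variety is a hyperplane complement. To our knowledge, Theorems \ref{thm:strata} and \ref{thm:products} are new for $r\geq3$ and general $N$.

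Flicker and Kazhdan \cite{FK} and Laumon \cite{Lau} studied the cohomology of $M^r_N$ by the trace formula, and Laumon identified its cuspidal part. The trace formula gives an alternating sum, in which a pure class can cancel against a class of the same weight in another degree. To see the individual groups we use the uniformization at $\infty$, as Schneider and Stuhler \cite{SS} did for cocompact groups. The analogous statement for the cohomology of arithmetic groups with constant coefficients is Harder's theorem \cite{Ha}. We control the Eisenstein series by a filtration whose construction is due to Franke \cite{Fr} over number fields.

\subsubsection*{Moduli of curves}
Excision along boundary strata is a familiar tool for moduli of curves. Petersen \cite{Pe} used it to show that the strata span the even cohomology of $\overline{\mathcal M}_{1,n}$, a statement parallel to Theorem \ref{thm:strata}. It is applied to Chow groups of products in genus zero by Bae and Schmitt \cite{BS}, and to pure cohomology in all genera by Canning, Larson and Payne \cite{CLP}.

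\subsection*{Outlook and open questions}
We do not treat the reductions of $X$ at places of $F$, nor products of more than two factors. For $r\geq3$, the determinant of $R(\pi)$ gives Tate classes on the $r$-th power of $X$ which our argument does not reach.

\medskip\noindent\textbf{Question 1.} Are these classes algebraic?

\medskip Theorem \ref{thm:strata} gives generators, and the divisor of a unit on a stratum gives a relation between them.

\medskip\noindent\textbf{Question 2.} Do these relations span all linear relations between the strata classes?

\subsection*{Structure of the paper}
Section \ref{sec:strata} describes the strata. Theorem \ref{thm:pure} is proved in Section \ref{sec:pure}, and Theorems \ref{thm:strata} and \ref{thm:products} in Section \ref{sec:tate}. Appendix \ref{app} constructs the filtration on automorphic forms.

\subsection*{Notation}
\begin{center}
\begin{tabular}{|c|l|}
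\hline
$\Ad$, $\Ad^\infty$ & the ad\`eles of $F$, and the ad\`eles away from $\infty$\\
$K(N)$ & the principal congruence subgroup of $\GL_r(\Ad^\infty)$\\
$\Gamma$ & the principal congruence subgroup of level $N$ in $\GL_r(A)$\\
$G$ & $\PGL_r(F_\infty)$\\
$V$ & $(N^{-1}A/A)^r$\\
$\Cusp^r_N$ & $W_{r-1}H^{r-1}(M^r_N)$, for $r\geq2$\\
\hline
\end{tabular}
\end{center}
Cohomology is taken over $\overline F$, and weights are those of \cite{De}. Until Section \ref{sec:primes} we fix a prime $\ell$ satisfying the condition of Theorem \ref{thm:pure} for the largest rank under consideration. The coefficient field is $E=\overline\QQ_\ell$, which we identify with $\mathbb C$. Parabolic induction and Jacquet functors are normalized.

\section{The boundary strata}\label{sec:strata}
The aim of this section is Proposition \ref{prop:strata}, which compares a stratum with a moduli space of lower rank. Fix a smooth toroidal compactification $X$ of $M=M^r_N$.

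\subsection{Log Drinfeld modules}
We use the following facts from \cite[\S1.2, \S1.3]{FKS}.
\begin{enumerate}[label=(F\arabic*)]
\item The universal Drinfeld module extends to a generalized Drinfeld module $(\cL,\phi)$ on $X$. Its fibres are Drinfeld modules of rank between $1$ and $r$. The level structure gives rational sections $\iota(a)$ of $\cL$ for $a\in V$. Locally, each $\iota(a)$ is either regular or a generator of $\cL$ divided by a monomial in the equations of the boundary branches.
\item Near each point there is an \emph{adapted} basis $e_0,\dots,e_{r-1}$ of $V$ over $A/N$. This means that the polar divisor of $\iota(a)$ contains that of $\iota(e_i)$ whenever $a\notin\langle e_0,\dots,e_{i-1}\rangle$.
\item With the log structure of its boundary, $X$ represents a subfunctor of the functor of isomorphism classes of log Drinfeld modules $(\cL,\phi,\iota)$ on saturated log schemes over $F$.
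\end{enumerate}

Let $k$ be an algebraically closed field containing $F$, and let $\mathbb K$ be an algebraic closure of $k(\!(t)\!)$, with its absolute value. For $x,y\in\mathbb K^\times$ write $x\sim y$ if $|x-y|<|x|$. An \emph{arc} is an $F$-morphism $\operatorname{Spec}k[\![t]\!]\to X$ which sends the generic point to $M$. After trivializing $\cL$, an arc gives a pair $(\phi,\iota)$ over $k[\![t]\!]$. The induced log Drinfeld module on the closed point consists of $\phi\bmod t$, the values of the regular $\iota(a)$ and the leading terms of the others. So (F3) implies:

\medskip\noindent $(*)$ \emph{If two arcs satisfy $\phi\equiv\phi'\bmod t$ and $\iota(a)\sim\iota'(a)$ for all $a\neq0$, then they pass through the same point of $X(k)$ and have the same order of contact with each branch of the boundary.}

\subsection{Leading terms of torsion points}
Consider an arc, and let $h$ be the rank of $\phi\bmod t$. Tate uniformization \cite[Proposition 7.2]{Dr} provides a Drinfeld module $\psi$ of rank $h$ over $k[\![t]\!]$ with $\psi\equiv\phi\bmod t$, and a free $A$-submodule $\Lambda\subset\psi(\mathbb K)$ of rank $r-h$. Every ball meets $\Lambda$ in a finite set, nonzero elements of $\Lambda$ have absolute value $>1$, and
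\[\exp(z)=z\prod_{0\neq\lambda\in\Lambda}(1-z/\lambda)\]
satisfies $\exp\circ\,\psi_a=\phi_a\circ\exp$. Put $\widetilde\Lambda=\psi_N^{-1}(\Lambda)$. Then $\exp$ and $\iota$ identify $\widetilde\Lambda/\Lambda$ with $V$. The nonzero elements of $\psi[N]$ are units, and all other nonzero elements of $\widetilde\Lambda$ have absolute value $>1$.

Call $z\in\widetilde\Lambda\setminus\Lambda$ \emph{reduced} if it has minimal absolute value in $z+\Lambda$. In this case $|z-\lambda|=\max(|z|,|\lambda|)$ for all $\lambda\in\Lambda$, and hence
\begin{equation}\label{eq:size}
|\exp(z)|=\beta(|z|),\qquad \beta(R)=R\prod_{\lambda\in\Lambda,\ 0<|\lambda|<R}R/|\lambda|\,.
\end{equation}
The function $\beta$ is strictly increasing. In particular, the $a\in V$ for which $\iota(a)$ has no pole form a free submodule isomorphic to $\psi[N]$. On it, $\iota$ reduces to a level $N$ structure on $\phi\bmod t$. If $(e_i)$ is adapted, this submodule is $\langle e_0,\dots,e_{h-1}\rangle$.

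\begin{lemma}\label{lem:leading}
Suppose that a basis $(e_i)$ is adapted for two arcs, that $\phi\equiv\phi'\bmod t$, and that $\iota(e_i)\sim\iota'(e_i)$ for all $i$. Then $\iota(a)\sim\iota'(a)$ for all $a\neq0$.
\end{lemma}

\begin{proof}
For $|z|>1$ and $0\neq a\in A$ we have
\begin{equation}\label{eq:top}
\psi_a(z)\sim c_a\,z^{q^{h\deg a}},
\end{equation}
where $c_a\in k^\times$ depends only on $\phi\bmod t$. Thus $\|z\|=(\log|z|)^{1/h}$ is a norm on the free $A$-module $\widetilde\Lambda/\psi[N]$, with $\|az\|=q^{\deg a}\|z\|$. Choose vectors $y_i$ successively, each of minimal norm outside the span of the previous ones. Then
\begin{equation}\label{eq:orth}
\Big\|\sum a_iy_i\Big\|=\max_i\|a_iy_i\|\,.
\end{equation}
Indeed, if the largest terms cancelled, we could keep their leading monomials and divide by a power of $T$ to shorten the last $y_i$ involved. In particular the $y_i$ form a basis. We call it a \emph{minimal basis}.

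For $i\geq h$ choose a reduced $z_i$ with $\exp(z_i)=\iota(e_i)$. We claim that $z_h,\dots,z_{r-1}$ is a minimal basis. Suppose that $z_h,\dots,z_{i-1}$ is the beginning of one, and let $y\in\widetilde\Lambda$ represent its next vector. The class of $y$ in $V$ is not in $\langle e_0,\dots,e_{i-1}\rangle$. So every element of $y+\Lambda$ lies outside the span of $\psi[N],z_h,\dots,z_{i-1}$, and $y$ is reduced. Adaptedness and \eqref{eq:size} give $|z_i|\leq|y|$. Since $z_i$ also lies outside this span, the claim follows.

We obtain
\[\widetilde\Lambda=\psi[N]\oplus\bigoplus_{i\geq h}Az_i,\qquad\Lambda=\bigoplus_{i\geq h}NAz_i,\]
and likewise for the second arc. Let $z\mapsto z'$ be the $A$-linear isomorphism $\widetilde\Lambda\to\widetilde\Lambda'$ which sends $z_i$ to $z_i'$ and commutes with the maps to $V$. On $\psi[N]\setminus0$ we have $z\sim z'$ by hypothesis. If $z_j\sim z_j'$ for all $j<i$, then \eqref{eq:top} and \eqref{eq:orth} show that $z\sim z'$ for all nonzero $z$ in the span of $\psi[N],z_h,\dots,z_{i-1}$.

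We now arrange $z_i\sim z_i'$ by induction on $i$. Every $\lambda\in\Lambda$ with $|\lambda|\leq|z_i|$ lies in the span of $z_h,\dots,z_{i-1}$, because $N$ is nonconstant. The same holds for $\Lambda'$. So $\beta$ and $\beta'$ agree up to $\min(|z_i|,|z_i'|)$, and \eqref{eq:size} gives $|z_i|=|z_i'|$. The polynomial
\[P(z)=z\prod_{\lambda\in\Lambda,\ 0<|\lambda|\leq|z_i|}(1-z/\lambda)\]
is additive. Comparing factors, we find $P(z_i)\sim\iota(e_i)\sim\iota'(e_i)\sim P(z_i')$. Hence $|P(z_i-z_i')|<|P(z_i)|$. This forces $|z_i-z_i'-\lambda|<|z_i|$ for some $\lambda\in\Lambda$ with $|\lambda|\leq|z_i|$. We replace $z_i$ by $z_i-\lambda$, which is again reduced.

At the end of the induction, $z\sim z'$ for all nonzero $z\in\widetilde\Lambda$. For $z\notin\Lambda$, the factors $(\lambda-z)/\lambda$ of $\exp(z)$ are then equivalent to the corresponding factors of $\exp'(z')$. This proves the lemma.
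\end{proof}

\subsection{The structure of a stratum}

\begin{proposition}\label{prop:strata}
Let $S$ be a stratum of $X$. There are integers $1\leq h\leq r$ and $n\geq0$ and a morphism
\[f=(g,u)\colon S\to M^h_N\times\GG_m^n\]
over $\overline F$ which is a universal homeomorphism onto an open subset. If $S$ lies in the boundary, then $h<r$.
\end{proposition}

\begin{proof}
Let $m$ be the codimension of $S$. The pole orders of the $\iota(a)$ along the $m$ branches through a point of $S$ are locally constant on $S$. So there is a basis $(e_i)$ adapted along all of $S$, and $\phi$ has constant rank $h$ on $S$. The sections $\iota(e_0),\dots,\iota(e_{h-1})$ define $g\colon S\to M^h_N$.

We trivialize $\cL$ near $S$ by $\iota(e_0)$. If $y_1,\dots,y_m$ are local equations of the branches, then
\[\iota(e_i)=(\text{unit})\cdot\prod_jy_j^{-p_{ij}}\qquad(h\leq i<r).\]
Up to the order of its columns, the matrix $(p_{ij})$ does not depend on the point of $S$. Let $D\subset\ZZ^{r-h}$ be the lattice of relations between its rows. For $b\in D$, the function $\prod\iota(e_i)^{b_i}$ is a unit along $S$. This defines $u\colon S\to\Hom(D,\GG_m)\cong\GG_m^n$.

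Through a point $x\in S(k)$ there are arcs with $y_j=c_jt^{w_j}$, for arbitrary $c_j\in k^\times$ and $w_j\in\ZZ_{>0}$. Along such an arc, $\iota(e_i)$ has a pole of order $\sum_jp_{ij}w_j$. As the $c_j$ vary, the vector of leading coefficients of the $\iota(e_i)$ runs through the entire fibre of $\GG_m^{r-h}\to\Hom(D,\GG_m)$ over $u(x)$.

If $f(x)=f(x')$, we can therefore choose arcs through $x$ and $x'$ which satisfy the hypotheses of Lemma \ref{lem:leading}. Then $x=x'$ by $(*)$, so $f$ is radicial. The matrix $(p_{ij})$ has rank $m$. Otherwise two different positive vectors $(w_j)$ would give the same pole orders, and the resulting arcs through $x$ would contradict Lemma \ref{lem:leading} and $(*)$. In particular $h\leq r-m$, and the target of $f$ has dimension
\[(h-1)+(r-h-m)=\dim S\,.\]
Both varieties are smooth, so the statement follows from Zariski's main theorem.
\end{proof}

\begin{corollary}\label{cor:strata}
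The pullback $g^*\colon W_jH^j(M^h_N)\to W_jH^j(S)$ is surjective for all $j$.
\end{corollary}

\begin{proof}
The pure cohomology of a torus is $H^0$. For a closed subset $Z$ of a smooth variety, $H^{j+1}_Z$ has weights $\geq j+1$, so restriction to an open subset is surjective on pure cohomology. Finally, a universal homeomorphism induces an isomorphism on \'etale cohomology.
\end{proof}

\section{The pure cohomology of the interior}\label{sec:pure}
In this section we prove Theorem \ref{thm:pure}. Let $M=M^r_N$ with $r\geq2$. We first express the eigenspaces of Frobenius at $\infty$ as Ext groups of representations of $G$, and then bound the degrees in which these groups can be nonzero.

\subsection{Uniformization at infinity}
The cuspidal support of the trivial representation of $G$ consists of the characters $|\cdot|^x$ for $x=\frac{1-r}2,\frac{3-r}2,\dots,\frac{r-1}2$. We regard these $r$ exponents as the vertices of a path. The irreducible representations with this cuspidal support are indexed by the sets $J$ of edges of the path \cite[\S2]{Ze}. The Jacquet module of $\tau_J$ along the Borel subgroup $B$ is the sum of those orderings of the vertices in which the larger exponent of an edge comes first exactly when the edge is in $J$. Thus $\tau_\emptyset$ is trivial, and the set of all edges gives the Steinberg representation. By \cite{Dat,Or},
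\begin{equation}\label{eq:ext}
\Ext^a_G(\tau_J,\tau_{J'})=\begin{cases}E&\text{if }a=|J\,\triangle\,J'|,\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\Omega$ be Drinfeld's symmetric space of dimension $r-1$ over $F_\infty$. By \cite{SS}, its geometric cohomology is
\[H^s(\Omega,\ZZ/\ell^n)=\Hom(v_s,\ZZ/\ell^n)(-s)\qquad(0\leq s\leq r-1),\]
and it vanishes in other degrees. Here $v_s$ is a generalized Steinberg representation over $\ZZ$. It is a free abelian group and a subquotient of $C^\infty(G/B,\ZZ)$. We have $v_s\otimes E=\tau_{J_s}$, where $J_s$ consists of the first $s$ edges from one end of the path. We label the vertices $0,\dots,r-1$ starting from this end, so that $J_s$ is the set of edges between $0$ and $s$.

Let $\cA$ be the space of automorphic forms on $\GL_r(F)\backslash\GL_r(\Ad)/F_\infty^\times K(N)$ which generate a representation of $G$ whose irreducible subquotients are all of the form $\tau_J$. Fix a lift $\Phi\in\Gal_{F_\infty}$ of the geometric Frobenius.

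\begin{proposition}\label{prop:unif}
The eigenvalues of $\Phi$ on $H^j(M)$ are among $1,q,\dots,q^{r-1}$. The generalized eigenspace of $q^s$ is isomorphic to $\Ext_G^{j-s}(\tau_{J_s},\cA)$, compatibly with the Hecke operators.
\end{proposition}

Since $\Gamma$ is not cocompact, we need a finiteness statement. Let $I\subset G$ be the standard Iwahori subgroup, let $\cH$ be its Hecke algebra over $\ZZ_\ell$, and let $\cP=C_c(G/I,\ZZ_\ell)$.

\begin{lemma}\label{lem:finite}
The module of coinvariants $\cP_\Gamma$ is finitely generated over $\cH$.
\end{lemma}

\begin{proof}
Let $I^-\subset\GL_r(A)$ be the subgroup of matrices which are lower triangular modulo $T$. The Birkhoff decomposition is $G=\bigsqcup_wI^-wI$, where $w$ runs over the extended affine Weyl group. Let $c\in I^-wI/I$ with $w$ of positive length, and choose a simple reflection $w_1$ such that $ww_1$ is shorter. The other chambers in the $w_1$-panel of $c$ all lie in $I^-ww_1I/I$. If $c'$ is one of them, then $\delta_{c'}T_{w_1}$ is the sum of $\delta_c$ and of functions supported on $I^-ww_1I/I$. By induction, $\cP$ is generated by the $\delta_c$ with $w$ of length zero. These have finitely many images in $\cP_\Gamma$, since $\Gamma\cap I^-$ has finite index in $I^-$.
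\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unif}]
The analytic space attached to $M_{F_\infty}$ is a finite union of copies of $\Gamma\backslash\Omega$, and $\Gamma$ acts freely on $\Omega$ \cite{Dr}. The double coset space on which $\cA$ is defined is the corresponding union of copies of $\Gamma\backslash G$. By the comparison theorem \cite{Be}, the cohomology of each component is the abutment of
\begin{equation}\label{eq:HS}
H^a\big(\Gamma,\Hom(v_s,\ZZ/\ell^n)\big)(-s)\ \Rightarrow\ H^{a+s}(\Gamma\backslash\Omega,\ZZ/\ell^n)\,.
\end{equation}

Put $v=v_s\otimes\ZZ_\ell$. It is resolved by the complex of oriented chains on the building of $G$ with coefficients $v^{U_x}$, where $U_x$ is the pro-$p$ radical of the parahoric subgroup of a facet $x$ \cite[Theorem 2.4]{MS}. The stabilizer of $x$ has pro-order prime to $\ell$. As $v$ is a subquotient of $C^\infty(G/B,\ZZ_\ell)$, the representation $v^{U_x}$ of the parahoric subgroup is a summand of a sum of permutation modules on the chambers containing $x$. So each term of the resolution is a summand of a finite sum of copies of $\cP$. The stabilizers in $\Gamma$ are finite $p$-groups, so $\cP$ is projective over $\ZZ_\ell[\Gamma]$. Therefore
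\[H_a(\Gamma,v)=\operatorname{Tor}^{\cH}_a(\cP_\Gamma,v^I)\,.\]
The algebra $\cH$ is noetherian and $v^I$ has finite rank. By Lemma \ref{lem:finite}, these groups are finitely generated over $\ZZ_\ell$. We may thus pass to the limit in \eqref{eq:HS} and extend scalars to $E$. The terms become $\Ext^a_{\cH_E}(\tau_{J_s}^I,\cP_\Gamma^*)(-s)$, where $\cP_\Gamma^*$ is the space of all functions $\Gamma\backslash G/I\to E$. Since $\Phi$ acts on them by $q^s$, the spectral sequence degenerates.

Let $\mathfrak m$ be the maximal ideal of the centre of $\cH_E$ which annihilates the $\tau_J^I$. Choose a resolution $\mathcal F_\bullet$ of $\cP_\Gamma\otimes E$ by finite free modules. By the Artin--Rees lemma, $\mathcal F_\bullet^*[\mathfrak m^\infty]$ is an injective resolution of $\cP_\Gamma^*[\mathfrak m^\infty]$. So the Ext groups do not change when we replace $\cP_\Gamma^*$ by $\cP_\Gamma^*[\mathfrak m^\infty]$. A function in this subspace generates an admissible representation of $G$, and hence is an automorphic form \cite[\S5]{BJ}. The sum of these subspaces over the components is therefore $\cA^I$. We conclude because the Iwahori block of $G$ is equivalent to the category of $\cH_E$-modules.
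\end{proof}

\subsection{The contribution of Eisenstein series}

\begin{definition}
A \emph{chain} $\Pi$ is a partition of the vertices into intervals $b$, together with a representation $\Pi_b$ of $\GL_{|b|}(\Ad)$ for each $b$, of one of two kinds:
\begin{enumerate}[label=\alph*)]
\item a character $\eta\circ\det$, where $\eta$ is a character of $F^\times\backslash\Ad^\times/F_\infty^\times$,
\item a cuspidal representation which is Steinberg at $\infty$, with $|b|\geq2$.
\end{enumerate}
The \emph{last interval} is the one containing the vertex $r-1$.
\end{definition}

Let $P$ be the standard parabolic subgroup whose blocks are the intervals, in decreasing order of exponents. Let $\cS_P$ be the space of functions on its Levi subgroup which are polynomials in the degrees of the determinants of the blocks and are invariant under the centre of $\GL_r(\Ad)$. Put
\[\mathcal I(\Pi)=\Big(\operatorname{Ind}_{P(\Ad)}^{\GL_r(\Ad)}\textstyle\bigotimes_b\Pi_b\otimes\delta_P^{1/2}\otimes\cS_P\Big)^{K(N)}.\]
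The next result is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:filtration}
The space $\cA$ has a finite filtration, stable under $G$ and the Hecke operators, whose graded pieces are finite direct sums of spaces $\mathcal I(\Pi)$. The chains with a single interval occur once each, and they form the first step of the filtration.
\end{proposition}

\begin{lemma}\label{lem:degree}
Let $\Pi$ be a chain with $c$ intervals, and suppose that $\Ext^a_G(\tau_{J_s},\mathcal I(\Pi))\neq0$. Then the last interval contains $s$. Moreover,
\begin{enumerate}[label=(\alph*)]
\item if the last interval carries a character, then $a\leq s-(c-1)$,
\item otherwise $a\geq r-1-s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Frobenius reciprocity, the Jacquet module of $\tau_{J_s}$ along $P$ has a component on which the centre of the Levi subgroup acts by $\delta_P^{1/2}$. In this component the intervals occur in decreasing order. So the $c-1$ edges joining different intervals lie in $J_s$, which means that the last interval contains $s$. The component is $\delta_P^{1/2}\otimes\bigotimes_b\tau_{J_s\cap b}$, where $J_s\cap b$ denotes the edges of $J_s$ inside $b$.

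The polynomial functions on a lattice have one-dimensional invariants and no higher cohomology. Hence the factor $\cS_P$ reduces the computation to the group $\prod_b\PGL_{|b|}(F_\infty)$. By \eqref{eq:ext} and the K\"unneth formula,
\begin{align*}
a={}&\#\{\text{edges in $J_s$ inside an interval of kind a)}\}\\
&+\#\{\text{edges not in $J_s$ inside an interval of kind b)}\}.
\end{align*}
All $r-1-s$ edges outside $J_s$ lie in the last interval, and $c-1$ of the $s$ edges of $J_s$ lie in no interval. This gives both bounds.
\end{proof}

\subsection{Galois representations}
The spaces $\cA$ and $H^*(M)$ decompose into generalized eigenspaces $\cA_\chi$ and $H^*(M)_\chi$ for the Hecke operators away from $N\infty$. Each eigensystem $\chi$ comes from a chain. If we break every interval of kind a) into single vertices, we obtain the cuspidal support of $\mathcal I(\Pi)$, which depends only on $\chi$. We call the resulting partition the \emph{partition of $\chi$}. We need two known results.

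\begin{enumerate}[label=(G\arabic*)]
\item (L.~Lafforgue \cite{Laf}.) A unitary cuspidal representation of $\GL_n(\Ad)$ is tempered at all places. It corresponds to an irreducible $n$-dimensional $\ell$-adic representation which is pure of weight zero. This correspondence is injective, and it is compatible with twists and with the local correspondence at all places.
\item (The congruence relation \cite{FK}, \cite[Chapter 6]{Fl}.) Let $\sigma_\chi$ be the semisimple representation of dimension $r$ whose Frobenius eigenvalues at almost all places $x$ are $q_x^{(r-1)/2}$ times the Satake parameters of $\chi$. For almost all $x$, every eigenvalue of Frobenius at $x$ on $H^*(M)_\chi$ is an eigenvalue on $\sigma_\chi$.
\end{enumerate}

By (G1), we have $\sigma_\chi=\bigoplus_b\sigma_b$, indexed by a partition of $\{0,\dots,r-1\}$ into intervals. The eigenvalues of $\Phi$ on $\sigma_b$ are the $q^s$ with $s\in b$, and $\sigma_b$ is pure of weight twice the midpoint of $b$. Depending on the conventions for the Hecke action, this partition is the partition of $\chi$ or its image under $s\mapsto r-1-s$. The argument below works in either case.

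\begin{proof}[Proof of Theorem \ref{thm:pure}]
Fix $\chi$ and $j>0$, and put $W=W_jH^j(M)_\chi$. Let $n$ be the size of the last interval in the partition of $\chi$.

\emph{Case $n=1$.} Suppose that $W\neq0$. By class field theory, $\det W$ has the same weight at $\infty$ as at the other places. So $\Phi$ has an eigenvalue $q^s$ on $W$ with $2s\leq j$. By Proposition \ref{prop:unif}, $\Ext^a_G(\tau_{J_s},\cA_\chi)\neq0$ for $a=j-s\geq s$.

Let $\mathcal C\subset\cA$ be the span of the characters $\eta\circ\det$. It consists of the functions which are constant on each copy of $\Gamma\backslash G$. By Proposition \ref{prop:filtration} and Lemma \ref{lem:degree}(a), the map
\[\Ext^a_G(\tau_{J_s},\mathcal C_\chi)\to\Ext^a_G(\tau_{J_s},\cA_\chi)\]
is surjective. On each component of $M$, a class in its image is restricted from $G$ to $\Gamma$, so it is invariant under $\GL_r(A)$. It therefore comes from the coarse moduli space of Drinfeld modules without level structure. This space is the quotient of an affine space by $\mu_{q^r-1}$ and has no cohomology in positive degree. This contradiction shows that $W=0$.

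\emph{Case $1<n<r$.} Suppose again that $W\neq0$. Lemma \ref{lem:degree}(b) gives $j\geq r-1$, so $j=r-1$ because $M$ is affine. By (G2) and purity, there is an interval $b$ with midpoint $(r-1)/2$ such that, at almost all places, every Frobenius eigenvalue on $W$ is an eigenvalue on $\sigma_b$. By Chebotarev's theorem, the same holds for every element of $\Gal_F$. So every eigenvalue $q^s$ of $\Phi$ on $W$ has $s\in b$.

The interval $b$ is symmetric, so it belongs to the partition of $\chi$. It is not the last interval, since $n<r$. But $s$ lies in the last interval by Lemma \ref{lem:degree}. Hence $W=0$.

\emph{Case $n=r$.} Now $\cA_\chi=\pi^{K(N)}$ for a cuspidal $\pi$ which is Steinberg at $\infty$. Write $\sigma(\pi)=\sigma_\chi$. By \eqref{eq:ext} and Proposition \ref{prop:unif}, $H^*(M)_\chi$ is concentrated in degree $r-1$. It has the form $(\pi^\infty)^{K(N)}\otimes R(\pi)$, where $\Phi$ acts on $R(\pi)$ with the $r$ eigenvalues $1,q,\dots,q^{r-1}$, each with multiplicity one.

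The inertia group at $\infty$ acts on $\sigma(\pi)$ with a single unipotent Jordan block. So the restriction of $\sigma(\pi)$ to any open subgroup is indecomposable. It is also semisimple, hence irreducible.

Let $\mathbf G$ be the Zariski closure of the image of $\Gal_F$ in $\GL(R(\pi))\times\GL(\sigma(\pi))$. By (G2), each eigenvalue of an element of $\mathbf G$ on $R(\pi)$ is an eigenvalue on $\sigma(\pi)$. The identity component of $\mathbf G$ contains a power of $\Phi$, so its general element has $r$ distinct eigenvalues on $R(\pi)$. The two characters therefore agree on the identity component. It follows that
\begin{equation}\label{eq:R}
R(\pi)\cong\sigma(\pi)\quad\text{on an open subgroup of }\Gal_F.
\end{equation}
In particular $R(\pi)$ is pure of weight $r-1$ and irreducible under every open subgroup.
\end{proof}

\section{Tate classes}\label{sec:tate}
We now combine the two previous sections. All strata and cycles below are defined over a finite extension of $F$. By a \emph{Galois map} we mean a linear map which commutes with some open subgroup of $\Gal_F$.

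\subsection{Generators}

\begin{proposition}\label{prop:generators}
Let $X$ be a smooth toroidal compactification of $M=M^r_N$.
\begin{enumerate}[label=(\alph*)]
\item The Tate classes of $X$ are spanned by the classes of the closures of the strata.
\item The kernel of $H^*(X)\to H^*(M)$ is the sum of the images of finitely many algebraic correspondences from smooth toroidal compactifications of rank less than $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X_d$ be the union of the strata of dimension at most $d$. Taking lowest weights in the excision sequence for Borel--Moore homology gives an exact sequence
\begin{equation}\label{eq:excision}
W_{-i}H_i(X_{d-1})\to W_{-i}H_i(X_d)\to\bigoplus_{\dim S=d}\big(W_{2d-i}H^{2d-i}(S)\big)(d)\to0\,.
\end{equation}
By Corollary \ref{cor:strata} and Theorem \ref{thm:pure}, the pure cohomology of $S$ is the sum of $H^0(S)$ and, if $h\geq2$, a quotient of $\Cusp^h_N$. The class of the closure of $S$ maps to a generator of $H^0(S)$. So the quotient of $H^*(X)$ by the span of the strata classes is a successive extension of Tate twists of representations $R(\pi)$ of dimension at least two. It has no nonzero Tate classes, which proves (a).

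For a boundary stratum $S$ of dimension $d$, choose a smooth toroidal compactification $X^h$ of $M^h_N$. Let $Z_S\subset X^h\times X_d$ be the closure of the transposed graph of $g$. It induces a map $H^*(X^h)\to H_*(X_d)$ with pure image. The restriction of this map to $S$ is the pullback by $g$, and its restriction to the other strata of dimension $d$ is zero. Since $H^*(X^h)$ surjects onto the pure cohomology of $M^h_N$, induction on $d$ in \eqref{eq:excision} shows that these images span the pure homology of the boundary. The latter surjects onto the kernel in (b), because $H^*(X)$ is pure.
\end{proof}

\subsection{Products}
A \emph{finite correspondence} from $M^r_N$ to $M^r_{N'}$ is an $E$-linear combination of subvarieties of the product which have dimension $r-1$ and are finite over both factors.

\begin{lemma}\label{lem:hecke}
Every Galois map $\Cusp^r_N\to\Cusp^r_{N'}$ is induced by a finite correspondence.
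\end{lemma}

\begin{proof}
In the limit over all levels, the cuspidal cohomology is $\bigoplus_\pi\pi^\infty\otimes R(\pi)$. Suppose that there is a nonzero Galois map $R(\pi)\to R(\pi')$. By irreducibility it is unique up to a scalar, and \eqref{eq:R} shows that $\sigma(\pi')$ is the twist of $\sigma(\pi)$ by a character of finite order. Both representations restrict to the Steinberg parameter at $\infty$, so this character is trivial on $\Gal_{F_\infty}$. By (G1), $\pi'=\pi\otimes(\eta\circ\det)$ for a character $\eta$ of $F^\times\backslash\Ad^\times/F_\infty^\times$.

At a sufficiently deep level, $\eta\circ\det$ is a locally constant function on the moduli space. Multiplication by it is induced by a linear combination of components of the diagonal. It is a Galois map which takes the $\pi$-part of the cohomology isomorphically to the $\pi'$-part.

The representations $\pi^\infty$ are irreducible and pairwise nonisomorphic. By the density theorem, composing this map on both sides with Hecke operators, including those which change the level, produces every element of
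\[\Hom\big((\pi^\infty)^{K(N)},(\pi'^\infty)^{K(N')}\big),\]
extended by zero on the other summands. These maps span all Galois maps.
\end{proof}

\begin{proposition}\label{prop:products}
Let $X,X'$ be smooth toroidal compactifications. Then $H^*(X)$ and $H^*(X\times X')$ are semisimple Galois representations, and all Tate classes of $X\times X'$ are algebraic.
\end{proposition}

\begin{proof}
We use induction on the larger rank $r$, which we take to be the rank of $X$. For $r=1$ both varieties have dimension zero. Let $r\geq2$.

Let $\mathsf B$ be the sum of $H^0(X)$ and the kernel of $H^*(X)\to H^*(M^r_N)$. By Theorem \ref{thm:pure}, $H^*(X)/\mathsf B=\Cusp^r_N$. By Proposition \ref{prop:generators}(b), $\mathsf B$ is a sum of images of algebraic correspondences from compactifications of lower rank. So $\mathsf B$ is semisimple, and its irreducible constituents have dimension less than $r$. Its orthogonal complement $\mathsf C$ under Poincar\'e duality is a twist of the dual of $\Cusp^r_N$. Thus $\mathsf B$ and $\mathsf C$ have no constituent in common on any open subgroup, and
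\[H^*(X)=\mathsf B\oplus\mathsf C,\qquad\mathsf C\cong\Cusp^r_N\,.\]
This proves that $H^*(X)$ is semisimple. If $X'$ has rank $r$, decompose $H^*(X')=\mathsf B'\oplus\mathsf C'$ in the same way. Otherwise put $\mathsf B'=H^*(X')$ and $\mathsf C'=0$. A tensor product of semisimple representations in characteristic zero is semisimple, so $H^*(X\times X')$ is semisimple.

The summands $\mathsf B\otimes\mathsf C'$ and $\mathsf C\otimes\mathsf B'$ contain no nonzero Tate classes. The summand $\mathsf B\otimes\mathsf B'$ is the image, under algebraic correspondences, of the cohomology of products of compactifications of lower rank. By semisimplicity its Tate classes lift to Tate classes of these products. They are algebraic by induction.

It remains to treat $\mathsf C\otimes\mathsf C'$ when both ranks are $r$. The diagonal of $X$ is the sum of a Tate class in $\mathsf B\otimes\mathsf B$ and a Tate class in $\mathsf C\otimes\mathsf C$. The first is algebraic, hence so is the second. This is the projector $\mathrm{pr}_{\mathsf C}$, and the same argument applies to $\mathrm{pr}_{\mathsf C'}$.

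A Tate class in $\mathsf C\otimes\mathsf C'$ is a Galois map $\mathsf C\to\mathsf C'$. By Lemma \ref{lem:hecke}, it is induced by a finite correspondence $Z$ on the open varieties. Since $Z$ is closed in $X\times M^r_{N'}$, the action of its closure $\overline Z$ is compatible with restriction to the open varieties. So the class is that of the algebraic correspondence $\mathrm{pr}_{\mathsf C'}\circ\overline Z\circ\mathrm{pr}_{\mathsf C}$.
\end{proof}

\subsection{Passing to all primes}\label{sec:primes}

\begin{proof}[Proof of Theorems \ref{thm:strata} and \ref{thm:products}]
Let $\ell_0$ be the prime used so far, and let $\ell\neq p$ be arbitrary. Let $L/F$ be finite. Write $n^i$ for the rank of $\CH^i(Y_L)$ modulo numerical equivalence, and put $H_\ell=H^{2i}(Y_{\overline F},\QQ_\ell(i))$. Let $\mathrm{Alg}_\ell\subset H_\ell$ be the span of the classes of cycles on $Y_L$. Let $m_\ell$ be the multiplicity of the trivial representation of $\Gal_L$ in the semisimplification of $H_\ell$. Then
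\begin{equation}\label{eq:chain}
n^i\leq\dim\mathrm{Alg}_\ell\leq\dim H_\ell^{\Gal_L}\leq m_\ell\,.
\end{equation}

For $\ell=\ell_0$ these are equalities. Indeed, Propositions \ref{prop:generators} and \ref{prop:products} give semisimplicity and, after taking norms of cycles down to $L$, the algebraicity of all invariants. Semisimplicity also makes the Poincar\'e pairing perfect on invariants.

The representation $H_\ell$ is pure of weight zero. So $m_\ell$ is the order of the pole at $s=1$ of its $L$-function, with or without finitely many Euler factors \cite{De}. The Euler factors at places of good reduction do not depend on $\ell$. Hence $m_\ell=m_{\ell_0}=n^i$, and \eqref{eq:chain} consists of equalities for every $\ell$.

This proves (c), and it proves (a) for finite extensions. The equality $n^i=\dim\mathrm{Alg}_\ell$ for all finite $L$ gives (b). If $L$ is finitely generated, the image of $\Gal_L$ in $\Gal_F$ is the Galois group of a finite extension of $F$ contained in $L$, so (a) follows in general.

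Finally, by Proposition \ref{prop:generators}(a) for $\ell_0$, the strata span the cycles on $X_{\overline F}$ modulo numerical equivalence. By (a) and (b), they span the Tate classes for every $\ell$.
\end{proof}

\appendix
\section{A filtration on automorphic forms}\label{app}
We prove Proposition \ref{prop:filtration} by the method of Franke \cite[\S6]{Fr}. The situation is simpler than his, because the cuspidal support at $\infty$ is multiplicity free. We use the theory of constant terms from \cite[Chapter I]{MW}, and the meromorphic continuation and constant term formula for Eisenstein series from \cite{BL}. Both references include function fields.

Let $\mathfrak a\subset\mathbb R^r$ be the hyperplane of vectors with sum zero, with the standard inner product. For a standard parabolic subgroup $P$, let $\mathfrak a_P\subset\mathfrak a$ consist of the vectors which are constant on the blocks, and let $\rho_P\in\mathfrak a_P$ correspond to $\delta_P^{1/2}$. By an exponent we mean the real part of an exponent normalized by $\delta_P^{1/2}$. For $f\in\cA$, the constant term along $P$ is a finite sum
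\[f_P=\sum_{\lambda\in\mathfrak a_P}f_{P,\lambda},\]
where $f_{P,\lambda}$ has central exponent $\lambda$. The map $f\mapsto f_P$ factors through the Jacquet module at $\infty$. So the cuspidal support at $\infty$ of each constituent of $f_P$ is obtained by distributing the $r$ vertices among the blocks. In particular only finitely many exponents occur.

For $\mu\in\mathfrak a$, let $\mu_+$ be the nearest point of the closed dominant chamber. Then $\mu_+-\mu$ is a nonnegative combination of simple roots orthogonal to $\mu_+$, and
\begin{equation}\label{eq:plus}
|\mu_+|=\max\{\langle\mu,\nu\rangle:\nu\text{ dominant},\ |\nu|\leq1\}\,.
\end{equation}
If $\mu\in\mathfrak a_Q$, then $\mu_+\in\mathfrak a_Q$. For $t\geq0$, let $\cA_{\leq t}$ be the space of $f\in\cA$ all of whose cuspidal exponents $\mu$ satisfy $|\mu_+|\leq t$. Define $\cA_{<t}$ similarly. This is a finite filtration, stable under $G$ and the Hecke operators.

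\begin{lemma}\label{lem:lead}
Let $f\in\cA_{\leq t}$, and let $\lambda\in\mathfrak a_P$ be dominant with $|\lambda|=t$. If $f_{P,\lambda}\neq0$, then $\lambda=\rho_P$ and $f_{P,\lambda}\in\bigoplus_\Pi\mathcal I(\Pi)$, where the sum is over the chains with parabolic subgroup $P$.
\end{lemma}

\begin{proof}
Choose $P'\subset P$ minimal with $f_{P',\lambda}\neq0$. A cuspidal exponent $\mu$ of $f_{P',\lambda}$ has $\langle\mu,\lambda\rangle=t^2$, so $\mu_+=\lambda$ by \eqref{eq:plus}. Thus $\lambda-\mu$ is a nonnegative combination of simple roots of the Levi subgroup of $P'$. By minimality, the projection of $\mu$ to $\mathfrak a_{P''}$ differs from $\lambda$ for every $P''\subsetneq P'$ containing the parabolic subgroup of $\mu$. By the criterion \cite[I.4.11]{MW}, $f_{P',\lambda}$ is therefore a sum of square integrable forms on the Levi subgroup, twisted by $\lambda$ and multiplied by elements of $\cS_{P'}$.

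Consider a discrete representation occurring in one of the blocks. By \cite{MW2}, it is the Speh representation built from $d$ copies of a unitary cuspidal representation $\pi$ of some $\GL_n$. Its cuspidal support at $\infty$ is multiplicity free and consists of characters $|\cdot|^x$, with $x$ in a single coset of $\ZZ$ in $\mathbb R$. Since $\pi_\infty$ is tempered, it must be the Steinberg representation, which is the trivial character if $n=1$. Multiplicity freeness also forces $n=1$ or $d=1$.

So each block carries a representation of kind a) or b), and its vertices form an interval. The entries of $\lambda$ are the average exponents of these disjoint intervals. As $\lambda$ is dominant, $\lambda=\rho_{P'}$. This vector lies in $\mathfrak a_P$ only if $P'=P$. Finally, the discrete spectrum has multiplicity one \cite{MW2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filtration}]
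By Lemma \ref{lem:lead} we have an equivariant map
\[\cA_{\leq t}\to\bigoplus_{\Pi:\ |\rho_P|=t}\mathcal I(\Pi),\qquad f\mapsto(f_{P,\rho_P})_P\,.\]
Only finitely many summands are nonzero, because the level is fixed. If $f$ has a cuspidal exponent $\mu$ with $|\mu_+|=t$, then $f_{P,\mu_+}\neq0$ for the parabolic subgroup $P$ defined by $\mu_+$. Together with the first step in the proof of Lemma \ref{lem:lead}, this shows that the kernel is $\cA_{<t}$. For $t=0$ the map is the identity on the sum of the chains with one interval. It remains to prove surjectivity for $t>0$.

Let $\xi$ be a $K(N)$-invariant vector in the representation induced from $\bigotimes_b\Pi_b$, and let $\mathcal E(\xi,\nu)$ be its Eisenstein series. Let $\mathcal O$ be the ring of holomorphic germs at $\nu=\rho_P$, with maximal ideal $\mathfrak n$. Choose $0\neq\theta\in\mathcal O$ such that $\theta\mathcal E$ and all terms of its constant terms are holomorphic. A polynomial $Q\in\cS_P$ corresponds to a constant coefficient differential operator evaluated at $\rho_P$, which is a linear functional on $\mathcal O$. By the Artin--Rees lemma, it extends to a functional $D_Q$ on $\theta^{-1}\mathcal O$ which vanishes on $\theta^{-1}\mathfrak n^e$ for some $e$. Then $f=D_Q\,\mathcal E(\xi,\cdot)$ belongs to $\cA$.

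By the constant term formula, the cuspidal exponents of $f$ have the form $w(\mu'+\rho_P)$. Here $\mu'$ is a cuspidal exponent of $\bigotimes_b\Pi_b$, and $w$ is a permutation which is increasing on each block of $P$. The vector $-w\mu'$ is a nonnegative combination of positive roots. So \eqref{eq:plus} gives
\[|(w\mu'+w\rho_P)_+|\leq|(w\rho_P)_+|\leq t\,.\]
The second inequality is strict unless $w\rho_P$ is dominant, which happens only for $w=1$. Hence $f\in\cA_{\leq t}$, and only the term $w=1$ contributes to its image. That image is $\xi\otimes Q\in\mathcal I(\Pi)$, and such vectors span $\mathcal I(\Pi)$.
\end{proof}

\end{document}
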